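\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fN}{\mathfrak{N}}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Homologically trivial cycles on $\Mbar_{1,n}$ via congruences modulo 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cycle predicted by Beilinson and Bloch is shown to exist for every
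eigenform of level one with odd functional equation. The $3$-adic
Abel--Jacobi map of $\Mbar_{1,n}$ over $\Q$ is shown to be onto the
Bloch--Kato Selmer group, for all $n$ and in all codimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a cuspidal eigenform of level one and weight $2k$. Its motive
occurs in the middle cohomology of $\Mbar_{1,2k-1}$, and its functional
equation has sign $(-1)^k$. For odd $k$ we have $L(f,k)=0$, and the
conjectures of Beilinson and Bloch \cite{Be, Bl} call for a nonzero
homologically trivial cycle over $\Q$ to account for this zero. We produce
such a cycle for all $f$.

The cycles are detected by the $p$-adic Abel--Jacobi map. For $X$ smooth and
proper over a number field $K$, let $\CH^i(X)_0$ be the group of homologically
trivial cycles of codimension $i$. Bloch and Kato \cite{BK} conjecture that
\[
 \AJ:\CH^i(X)_0\otimes\Q_p\longrightarrow
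 H^1\big(K,H^{2i-1}(X_{\overline K},\Q_p(i))\big)
\]
is an isomorphism onto their Selmer group, which we denote by $\Sel$. For an
elliptic curve, surjectivity amounts to the finiteness of the $p$-part of the
Tate--Shafarevich group.

From now on $p=3$ and $K=\Q(\sqrt{-11})$. Let $V_f$ be the self-dual
$3$-adic representation attached to $f$. In Section 2 we write down a Heegner
cycle $Z_k$ of codimension $k$ on $\Mbar_{1,2k-1}$. Denote by $\AJ_f(Z_k)$ the
component of its class in $H^1(K,V_f)$. The argument has two steps.
\begin{enumerate}
\item If $\AJ_f(Z_k)=0$, then a certain $3$-adic modular function vanishes at
a CM point. Modulo $3$ this function is $1/j$, whatever $f$ is, so it cannot
vanish there.
\item A count in Galois cohomology modulo $3$ gives $\dim\Sel(K,V_f)\le1$.
\end{enumerate}
Together, (1) and (2) determine the Selmer group and a generator of it.

The prime and the field are chosen for three reasons. First, all eigenforms of
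level one have the same Hecke eigenvalues modulo $3$, so a single computation
covers all weights. Second, $3$ splits in $K$, so the CM point is ordinary.
Third, $K$ has class number one, so there is no sum over ideal classes in
which terms could cancel.

\begin{theorem*}
Let $f$ be a normalized cuspidal eigenform of level one and weight $2k$, with
coefficients in a finite extension of $\Q_3$.
\begin{enumerate}
\item[(a)] The class $\AJ_f(Z_k)$ is nonzero and spans $\Sel(K,V_f)$.
\item[(b)] If $k$ is odd, then $Z_k$ is defined over $\Q$ and $\Sel(\Q,V_f)$ is
the line spanned by $\AJ_f(Z_k)$. If $k$ is even, then $\Sel(\Q,V_f)=0$.
\item[(c)] For all $n\ge1$ and all $i$, the Abel--Jacobi classes of cycles
defined over $\Q$ span
\[
 \Sel\big(\Q,H^{2i-1}(\Mbar_{1,n,\overline\Q},\Q_3(i))\big).
\]
\end{enumerate}
\end{theorem*}

\begin{corollary*}
The Hecke translates of $Z_k$ span a space of dimension at least
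$\dim S_{2k}(\mathrm{SL}_2(\Z))$, even modulo algebraic equivalence over $\C$.
For odd $k$ these cycles are defined over $\Q$.
\end{corollary*}

\begin{remarks*}
(i) Nontrivial CM cycles in weight four were found by Schoen \cite{Sch}.
Zhang's height formula \cite{Zh} shows that a Heegner cycle is nonzero when
the central derivative of the $L$-function of $f$ over $K$ is nonzero. This
can be tested numerically for a given $f$, but is not known for all $f$.
Nekov\'a\v{r} \cite{Ne} proved that the Selmer group has dimension one if the
Abel--Jacobi class is nonzero, for $p$ outside a finite set. Castella and
Hsieh \cite{CH} obtained nonvanishing for almost all characters of an
anticyclotomic tower, which does not decide the case of the trivial
character. The Theorem needs no hypothesis on $f$.

(ii) The use of Eisenstein primes to detect Heegner points goes back to Mazur
\cite{Ma}. The closest earlier works are those of Kriz \cite{Kr} and Kriz--Li
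\cite{KL}, and we owe to them the idea of reducing the formula of
Bertolini--Darmon--Prasanna \cite{BDP} modulo such a prime. They compare $f$
with an Eisenstein series and arrive at conditions on Bernoulli numbers or
class numbers. Here the comparison is with $1/j$, and no condition is left.
Step (2) is a residual computation of the kind made by
Castella--Grossi--Lee--Skinner \cite{CGLS}. It uses no Euler system.

(iii) A candidate for the cycle of weight $18$ on $\Mbar_{2,14}$ was recently
constructed in \cite{CKPPPS}. Our cycles live in genus one, and we make no
claim about that candidate. Nor do we prove that $L'(f,k)\ne0$ for odd $k$,
that $\AJ$ is injective, or that (c) holds at other primes.
\end{remarks*}

\section{Cycles on $\Mbar_{1,2k-1}$}

Chow groups have rational coefficients. Until Section 5 we fix $k\ge2$ and put
\[
 n=2k-1,\qquad r=2k-2,\qquad
 \epsilon=\frac1{n!}\sum_{\sigma\in\mathfrak S_n}\mathrm{sgn}(\sigma)\,\sigma .
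\]

By Consani--Faber \cite{CF}, $\epsilon H^*(\Mbar_{1,n})$ lies in degree $n$
and is the parabolic cohomology $S[2k]$ of weight $2k$ and level one. It has
Hodge types $(n,0)$ and $(0,n)$, and its holomorphic part consists of the forms
\[
 \omega_f=(2\pi i)^n f(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_r ,
 \qquad f\in S_{2k}(\mathrm{SL}_2(\Z)).
\]
The Hecke operators on $S[2k]$ are self-adjoint and are induced by
correspondences defined over $\Q$. Let $L$ be a sufficiently large finite
extension of $\Q_3$, with ring of integers $\cO_L$ and maximal ideal $\fm$.
In $3$-adic cohomology,
\[
 S[2k](k)\otimes L=\bigoplus_f V_f ,
\]
where $f=\sum a_mq^m$ runs over the normalized eigenforms. Each $V_f$ is
two-dimensional, unramified outside $3$, crystalline at $3$, pure of weight
$-1$, and irreducible \cite{Sc, Ri}. We will use twice the classical
congruence (see \cite{Ha})
\begin{equation}\label{cong}
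 a_\ell\equiv1+\ell\pmod{\fm}\qquad\text{for all primes }\ell\ne3 .
\end{equation}

Let $\cM^{ct}_{1,n}\to\cM_{1,1}$ send a curve of compact type to its Jacobian,
and let $B_E$ be the fiber over an elliptic curve $E$. It is smooth and
projective. Contracting the rational components gives an
$\mathfrak S_n$-equivariant birational morphism $b:B_E\to E^n/E=E^r$.

\begin{lemma}\label{fiber}
On $H^*(E^r)$, the operator $\epsilon$ is the projection onto
$\Sym^rH^1(E)$. The map $b_*$ is an isomorphism on the images of $\epsilon$.
\end{lemma}

\begin{proof}
This is essentially in \cite{CF}, and we include the argument. Let $R$ be the
standard $r$-dimensional representation of $\mathfrak S_n$. Then
\[
 H^*(E^r)=\Lambda^*(H^1(E)\otimes R)
 =\bigoplus_{s,s'}\Lambda^sR\otimes\Lambda^{s'}R .
\]
The sign character occurs in $\Lambda^sR\otimes\Lambda^{s'}R$ once if
$s+s'=r$, and not otherwise. Hence, as a representation of
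$\mathrm{SL}(H^1(E))$, the image of $\epsilon$ is $\Sym^rH^1(E)$. This
representation occurs only once in $H^*(E^r)$, which proves the first claim.

The boundary divisors of $B_E$ have the form
$B'\times\Mbar_{0,I\cup\{\bullet\}}$ with $|I|\ge2$. The cohomology of the
second factor is spanned by classes of strata, and each of these is fixed by a
transposition of $I$. So $\epsilon$ kills every class pushed forward from the
boundary. The quotient of $H^*(B_E)$ by these classes is the lowest weight
cohomology of the interior, which is a quotient of $H^*(E^r)$. Thus
$\dim\epsilon H^*(B_E)\le\dim\epsilon H^*(E^r)$. Since $b_*$ is onto, the
second claim follows.
\end{proof}

Let $A$ be the elliptic curve
\[
 y^2+y=x^3-x^2-7x+10 .
\]
It has conductor $121$, $j$-invariant $-2^{15}$, and complex multiplication by
$\cO_K$. Put $\delta=\sqrt{-11}$ and $\pi=(1+\delta)/2$. Then $3=\pi\bar\pi$,
so $A$ has good ordinary reduction at $3$. We write $\fp=(\pi)$ and identify
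$K_\fp$ with $\Q_3$.

Let $Y^\pm\subset B_A$ be the closure of the locus of pointed curves
\[
 (A;\,0,\;x_1,\pm\delta x_1,\;\dots,\;x_{k-1},\pm\delta x_{k-1}),
\]
with the same sign throughout. It has dimension $k-1$. Set
\[
 \tilde z=\epsilon\big([Y^+]+(-1)^{k-1}[Y^-]\big),\qquad z=b_*\tilde z,
\]
and let $Z_k$ be the pushforward of $\tilde z$ to $\Mbar_{1,n}$.

The cycle $Z_k$ is homologically trivial, because
$\epsilon H^{2k}(\Mbar_{1,n})=0$. It is defined over $K$. Conjugation
exchanges $Y^+$ and $Y^-$, so
\begin{equation}\label{sign}
 \overline{Z}_k=(-1)^{k-1}Z_k .
\end{equation}

Let $\omega,\eta$ be a symplectic basis of $H^1_{dR}(A/K)$ made of
eigenvectors of $\delta$, with $\omega$ holomorphic. Then $\eta$ spans the unit
root line over $K_\fp$. The eigenvalues of $\delta$ are opposite and nonzero,
so the component of its graph in $\Sym^2H^1(A)$ is a nonzero multiple $\xi$
of $\omega\eta$. For $-\delta$ the component is $-\xi$. Lemma \ref{fiber} gives
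\begin{equation}\label{class}
 [z]=2\,\xi^{k-1}=c\,(\omega\eta)^{k-1}\in\Sym^rH^1_{dR}(A),\qquad c\ne0 .
\end{equation}

\section{Setting $\AJ_f(Z_k)=0$}

The results of \cite{BDP} are stated for an auxiliary level, so we first move
the cycle to level $5$.

Let $W\to X_1(5)$ be the Kuga--Sato variety of dimension $n$. It has good
reduction at $3$. The prime $5$ splits in $K$; let $\fN$ be a prime above it.
Choose a finite unramified extension $F$ of $K_\fp$ over which the points of
$A[\fN]$ are defined, and enlarge $L$ to contain $F$. In this section $t$
always denotes a nonzero point of $A[\fN]$. It gives a point
$P_t=(A,t)$ of $X_1(5)(F)$.

Choose a smooth projective compactification $\widetilde W$ of
$\cM^{ct}_{1,n}\times_{\cM_{1,1}}Y_1(5)$ on which the two natural maps
\[
 W\xleftarrow{\ u\ }\widetilde W\xrightarrow{\ v\ }\Mbar_{1,n}
\]
are morphisms. Here $\Mbar_{1,n}$ may be replaced by its coarse space, and $u$
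is birational. The fiber of $\widetilde W$ over $P_t$ is $B_A$. Let
$\tilde z_t$ be the copy of $\tilde z$ in this fiber. By Lemma \ref{fiber},
its class in the fiber lies in $\Sym^rH^1(A)$, which has no monodromy
coinvariants. So $\tilde z_t$ is homologically trivial on $\widetilde W$. We
have $v_*\tilde z_t=Z_k$, while $z_t:=u_*\tilde z_t$ is the copy of $z$ in the
fiber $A^r$ of $W$.

Put $\iota=u_*v^*:S[2k]\to H^n(W)$. The operator $u^*u_*$ fixes holomorphic
forms and their conjugates. Hence $v^*=u^*\iota$ on $S[2k]$, and
$\iota\omega_f$ is the form attached to $f$ on $W$, which we also call
$\omega_f$. Transposing gives $\epsilon v_*=\iota^\vee u_*$, and therefore
\begin{equation}\label{transfer}
 \AJ(Z_k)=\iota^\vee\AJ(z_t)\quad\text{in }H^1(F,S[2k](k)).
\end{equation}

Abel--Jacobi classes on a variety with good reduction are crystalline
\cite{Ni}. By \eqref{transfer} and \eqref{sign}, $\AJ_f(Z_k)$ is crystalline at
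both primes above $3$. At any other finite place $w$, purity gives
$H^0(K_w,V_f)=H^2(K_w,V_f)=0$, hence $H^1(K_w,V_f)=0$. Thus
\[
 \AJ_f(Z_k)\in\Sel(K,V_f).
\]

The Bloch--Kato logarithm of $\AJ(z_t)$ is a linear form $\log z_t$ on
$\mathrm{Fil}^kH^n_{dR}(W/F)$. To compute it we quote two results from
\cite[\S\S3.7--3.8]{BDP}, with scalars extended to $L$.

Let $F_f$ be the Coleman primitive of $\omega_f$. It is a locally analytic
section of $\Sym^rH^1_{dR}$ over the ordinary locus $X^{\mathrm{ord}}$ of
$X_1(5)$. Let
\[
 G=\big\langle F_f,(\omega\eta)^{k-1}\big\rangle ,
\]
where at each point $\omega,\eta$ is a symplectic basis with $\omega$
holomorphic and $\eta$ in the unit root line. The product $\omega\eta$ does not
depend on the basis, so $G$ is a function on $X^{\mathrm{ord}}$. Let $\Phi$ be
the self-map of $X^{\mathrm{ord}}$ given by the quotient by the canonical
subgroup. Let $\Delta_t$ be the generalized Heegner cycle on $W\times A^r$
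attached to the identity of $(A,t)$. It is the diagonal of $A^r\times A^r$,
placed over $P_t$ and projected to $\Sym^rH^1$ in both factors.

\begin{enumerate}
\item[(A)] For $\alpha\in\Sym^rH^1_{dR}(A/F)$,
\[
 (\log\Delta_t)(\omega_f\wedge\alpha)=\pm\langle F_f(P_t),\alpha\rangle .
\]
\item[(B)] We have
\[
 G-3^{-k}a_3\,G\circ\Phi+3^{-1}\,G\circ\Phi^2=\pm(k-1)!\,h,
\]
where $h$ is the $3$-adic modular form of weight zero, that is, the rigid
function on $X^{\mathrm{ord}}$, with $q$-expansion
\[
 h=\sum_{3\nmid m}a_m\,m^{-k}q^m .
\]
\end{enumerate}

\begin{lemma}\label{necessary}
If $\AJ_f(Z_k)=0$, then $h(P_t)=0$ for all $t$.
\end{lemma}

\begin{proof}
View $\Delta_t$ as a correspondence from $A^r$ to $W$. The cycles $z_t$ and
$\Delta_{t*}z$ lie in the fiber over $P_t$ and are homologous there. So the
Abel--Jacobi class of their difference comes from that fiber by the Gysin map.
Its logarithm kills $\omega_f$, since $\omega_f$ restricts to zero on the
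fiber. By (A) and \eqref{class},
\[
 (\log z_t)(\omega_f)=\pm(\log\Delta_t)(\omega_f\wedge[z])=\pm c\,G(P_t).
\]
By \eqref{transfer}, the left side is the value on $\omega_f$ of the logarithm
of $\AJ_f(Z_k)$. So $G(P_t)=0$ for all $t$.

The canonical subgroup of $A$ is $A[\pi]$, and multiplication by $\pi$
identifies $A/A[\pi]$ with $A$ and preserves $A[\fN]$. Thus $\Phi$ permutes the
points $P_t$. The lemma now follows from (B).
\end{proof}

\begin{lemma}\label{unit}
The function $h$ takes unit values everywhere on $X^{\mathrm{ord}}$.
\end{lemma}

\begin{proof}
Write $\sigma(m)$ for the sum of the divisors of $m$. Since
$\ell^{2k-1}\equiv\ell\pmod 3$, the Hecke recursions and \eqref{cong} give
$a_m\equiv\sigma(m)\pmod\fm$ whenever $3\nmid m$. If $m\equiv1\pmod3$, then
$m^{-k}\equiv1$. If $m\equiv2\pmod3$, then each divisor $d$ cancels against
$m/d$, so $\sigma(m)\equiv0$. In both cases the factor $m^{-k}$ drops out, and
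\[
 h\equiv\sum_{3\nmid m}\sigma(m)q^m\pmod\fm .
\]
The right side does not depend on $f$. It is congruent to the discriminant form
$\Delta$, by \eqref{cong} for $\Delta$ and the fact that $3$ divides
$\tau(3)=252$. As $E_4\equiv1\pmod3$, we get a congruence of $q$-expansions
\[
 h\equiv\Delta/E_4^3=1/j\pmod\fm .
\]

The only supersingular $j$-invariant in characteristic $3$ is $0$. So $1/j$ is
a rigid function on the affinoid $X^{\mathrm{ord}}$, also after the residue
discs of the cusps are filled in. The function $h$ extends to these discs too.
The reduction of the enlarged affinoid is smooth and geometrically irreducible,
so the supremum norm of a function on it is the supremum of the absolute values
of its $q$-expansion coefficients. Hence $|h-1/j|<1$ at every point. At the
points of $X^{\mathrm{ord}}$, which are the elliptic curves with good ordinary
reduction, we have $|j|=1$ and therefore $|h|=1$.
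\end{proof}

Lemmas \ref{necessary} and \ref{unit} together give
\begin{equation}\label{nonzero}
 \AJ_f(Z_k)\ne0\qquad\text{for every eigenform }f.
\end{equation}

\section{Bounding the Selmer group}

Let $\Gamma$ be the Galois group of the maximal extension of $K$ unramified
outside $3$. Then $\Sel(K,V_f)\subset H^1(\Gamma,V_f)$.

\begin{lemma}\label{local}
The restriction map $H^1(\Gamma,V_f)\to H^1(K_\fp,V_f)$ is injective.
\end{lemma}

\begin{proof}
Call a finite $\Gamma$-module $M$ \emph{good} if restriction to $K_\fp$ is
bijective on $H^0$ and injective on $H^1$. This means that the relative
cohomology groups in degrees $0$ and $1$ vanish. By the long exact sequence, an
extension of good modules is good.

We claim that $\F_3$ and $\mu_3$ are good. The condition on $H^0$ holds, since
$\Q_3$ has no primitive cube root of unity. For $H^1$ we need one number. The
elements $\pi,\bar\pi$ are the roots of $x^2-x+3$. The unit root of this
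polynomial in $\Z_3$ is congruent to $7$ modulo $9$, whereas cubes of units are
congruent to $\pm1$. So the unit root generates $\Z_3^\times$ modulo cubes.

Since $K$ has class number one and units $\pm1$, Kummer theory shows that
$H^1(\Gamma,\mu_3)$ has basis $\pi,\bar\pi$. In $K_\fp$ the first is a
uniformizer and the second is the unit root. So they remain independent modulo
cubes, and $\mu_3$ is good.

An element of $H^1(\Gamma,\F_3)$ is a character $\chi$ of the id\`ele class
group, unramified outside $3$. Suppose that $\chi$ is trivial on
$K_\fp^\times$. As the class number is one, $\chi$ is determined by its
restriction to $\cO_{\bar\fp}^\times=\Z_3^\times$. Evaluating $\chi$ on the
principal id\`ele $\pi$ shows that this restriction kills the unit root. Hence
$\chi=0$, and $\F_3$ is good.

Now let $T\subset V_f$ be a stable lattice. By \eqref{cong}, the
semisimplification of $T/\fm T$ is the sum of the trivial character and the
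cyclotomic character modulo $3$. Duals and Tate twists do not change this sum,
because the cyclotomic character has order two. So every $T/\fm^sT$ is an
iterated extension of copies of $\F_3$ and $\mu_3$, and is good. Passing to the
inverse limit and inverting $3$ proves the lemma.
\end{proof}

By Lemma \ref{local}, $\Sel(K,V_f)$ embeds in the space of crystalline classes
in $H^1(K_\fp,V_f)$. By \cite[\S3]{BK} this space has dimension
\[
 \dim D_{dR}(V_f)/\mathrm{Fil}^0+\dim H^0(K_\fp,V_f)=1+0 .
\]
Indeed, the Hodge filtration of $V_f$ jumps at $-k$ and $k-1$, and neither
number is $0$. With \eqref{nonzero}, this proves part (a) of the Theorem.

The group $\Sel(\Q,V_f)$ is the part of $\Sel(K,V_f)$ fixed by conjugation. By
\eqref{sign}, conjugation acts on the line $\Sel(K,V_f)$ by $(-1)^{k-1}$, and
$Z_k$ descends to $\Q$ when $k$ is odd. This proves (b).

\section{All of the odd cohomology}

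Now let $n$ be arbitrary. The next lemma is known; compare \cite[\S2]{CLP}.

\begin{lemma}\label{odd}
The group $H^{2i-1}(\Mbar_{1,n})(i)$ is spanned by images of the spaces
$S[2k](k)$, $k\le i$, under correspondences defined over $\Q$.
\end{lemma}

\begin{proof}
We use induction on $n$. Put $d=2i-1$. The boundary divisors are images of
$\Mbar_{0,n+2}$ and of products $\Mbar_{1,m}\times\Mbar_{0,n-m+2}$ with $m<n$.
In genus zero the cohomology is spanned by strata. So the claim holds for the
classes pushed forward from the boundary.

The quotient by these classes is $W_dH^d(\cM_{1,n})$. It is a quotient of
$W_dH^d(\mathcal E^{n-1})$, where $\mathcal E^{n-1}$ is the fiber power of the
universal elliptic curve. As $d$ is odd,
$H^d(\mathcal E^{n-1})=H^1(\cM_{1,1},\mathcal H^{d-1})$, where
$\mathcal H^{d-1}$ is the local system with fiber $H^{d-1}(E^{n-1})$. By the
K\"unneth and Clebsch--Gordan formulas, this semisimple local system is spanned
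by two kinds of pieces. The first are the multiples of the divisors
$\{x_s=0\}$ and $\{x_s=x_{s'}\}$, whose contributions vanish on $\cM_{1,n}$.
The second are the copies of $\Sym^{d-1}H^1$ pulled back from $d-1$ of the
factors. Their contributions in lowest weight are the pullbacks of $S[2i]$
along forgetful maps to $\Mbar_{1,d}$.
\end{proof}

The Hecke algebra of weight $2k$, tensored with $L$, contains the projectors
onto the individual $V_f$. So by (b), $\Sel(\Q,S[2k](k))$ is spanned by the
classes of the Hecke translates of $Z_k$ when $k$ is odd, and is zero when $k$
is even.

Lemma \ref{odd} gives a surjection
\[
 \bigoplus_\nu S[2k_\nu](k_\nu)\longrightarrow H^{2i-1}(\Mbar_{1,n})(i)
\]
induced by correspondences over $\Q$. Its source is a semisimple Galois
representation. Hence it splits, and it induces a surjection of Selmer groups.
Since $\AJ$ commutes with correspondences, part (c) follows.

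It remains to prove the Corollary. Let $T$ be a rational combination of Hecke
correspondences that acts nontrivially on $S_{2k}(\mathrm{SL}_2(\Z))$. By
\eqref{nonzero}, the component of $\AJ(TZ_k)$ in $H^1(K,S[2k](k))$ is nonzero.
It stays nonzero over every finite extension of $K$.

Suppose that $TZ_k$ were algebraically trivial over $\C$, and hence over
$\overline\Q$. Over some number field it would be the image of a divisor of
degree zero on a smooth projective curve $C$ under a correspondence. The above
component would then come from the induced map $H^1(C)(1)\to S[2k](k)$. This
map is zero, because the source has Hodge types $(0,-1)$, $(-1,0)$ and the
target has types $(k-1,-k)$, $(-k,k-1)$. This is a contradiction. The Hecke
algebra has dimension $\dim S_{2k}(\mathrm{SL}_2(\Z))$ over $\Q$, so the
Corollary is proved.

\end{document}
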